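\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}

\title{A superpolynomial improvement for the diagonal bipartite Ramsey number $b(t,t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The diagonal bipartite Ramsey number $b(t,t)$ is the least $n$ for which no two-coloring of the edges of $K_{n,n}$ avoids a monochromatic $K_{t,t}$. The best upper bound so far, due to Mubayi, is $O(2^t)$. We prove that
\[
b(t,t)\le 2^{\,t-(1/16-o(1))(\log_2 t)^2}.
\]
The bound holds for the Zarankiewicz problem as well: at every fixed edge density $p$, a copy of $K_{t,t}$ is forced once the parts have size $p^{-t}e^{-c\log^2 t}$, for some $c=c(p)>0$. This gives superpolynomial savings for any fixed number of colors and for the ordinary Ramsey number of $K_{t,t}$.
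\end{abstract}

\section{Introduction}

Following Beineke and Schwenk \cite{BS}, let $b(s,t)$ denote the least $n$ such that, however the edges of $K_{n,n}$ are colored blue and red, there is a blue $K_{s,s}$ or a red $K_{t,t}$. In their paper on this function, Bal and Bennett \cite{BB} prove that $b(2,t)=\Omega(t^{3/2}/\log t)$ and draw attention to the gap between the bounds in the diagonal case $s=t$. The diagonal case is our subject. At the time of \cite{BB} the bounds were
\[
\frac{\sqrt2}{e}\,t\,2^{t/2}\le b(t,t)\le (1+o(1))\,2^{t+1}\log_2 t ,
\]
the first proved by Hattingh and Henning \cite{HH} and the second by Conlon \cite{Con08}.

The upper bound is closely tied to the Zarankiewicz problem, since one of the two colors has density at least $1/2$. The argument of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST} finds a $K_{t,t}$ in such a graph when $n$ is a large enough multiple of $t2^t$; see also Irving \cite{Irv}. Conlon used both colors to replace the factor $t$ by $\log t$. Recently Mubayi \cite{Mub}, with a proof that he credits to GPT-6 Astra, removed this factor altogether, both for $b(t,t)$ and for graphs of density $1/2$. Person \cite{Per} gave another proof that $b(t,t)=O(2^t)$. The value $2^t$ is a natural place to stop. In a random bipartite graph of density $1/2$ with parts of size $n$, a given set of $t$ vertices on one side has on average $n2^{-t}$ common neighbors. So for $n=o(2^t)$ most such sets have none, while we need one with $t$ of them.

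The ordinary Ramsey number $R(t,t)$ had a similar barrier at the Erd\H{o}s--Szekeres bound. Thomason \cite{Tho} improved that bound by a polynomial factor, Conlon \cite{Con09} by a superpolynomial factor, and Sah \cite{Sah} by a factor $e^{c\log^2 t}$. Campos, Griffiths, Morris and Sahasrabudhe \cite{CGMS} then obtained an exponential improvement. Our main result takes $b(t,t)$ below $2^t$ by a factor of the same shape as Sah's, by a different method.

\begin{theorem}\label{thm:main}
As $t\to\infty$,
\[
b(t,t)\le 2^{\,t-(1/16-o(1))(\log_2 t)^2}.
\]
\end{theorem}

Only one color is needed. Logarithms are natural unless a base is shown. Put
\[
H(p)=-p\log p-(1-p)\log(1-p),\qquad c_p=\frac{p}{4H(p)\log(2/p)} .
\]

\begin{theorem}\label{thm:density}
Fix $0<p<1$ and $0<c<c_p$, and let $t$ be sufficiently large. If
\[
n\ge p^{-t+c\log^2 t},
\]
then every subgraph of $K_{n,n}$ with at least $(p-1/t)n^2$ edges contains $K_{t,t}$.
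\end{theorem}

For example, every subgraph of $K_{n,n}$ with at least half of the edges contains a $K_{t,t}$ with
$t\ge\log_2 n+(1/16-o(1))(\log_2\log_2 n)^2$. Theorem \ref{thm:density} also applies to more colors, to complete host graphs and to the near-diagonal case.

\begin{corollary}\label{cor:ramsey}
\begin{enumerate}
\item[(i)] Fix an integer $q\ge2$ and $0<c<c_{1/q}$. If $t$ is sufficiently large and $n\ge q^{\,t-c\log^2t}$, then every $q$-coloring of the edges of $K_{n,n}$, or of $K_n$, contains a monochromatic $K_{t,t}$.
\item[(ii)] Fix $C>0$ and let $p\in(0,1)$ satisfy $p=(1-p)^C$. Then
$b(s,\lceil Cs\rceil)\le p^{-s}e^{-\Omega(\log^2 s)}$ as $s\to\infty$.
\end{enumerate}
\end{corollary}

\section{Proof of Theorem \ref{thm:density}}\label{sec:proof}

We call the vertices on the two sides \emph{rows} and \emph{columns}. Here is the idea for $p=1/2$. We start from a complete bipartite graph with $\Theta(\log^2t)$ columns too few and with $t+x$ rows, and we trade the surplus $x$ for new columns. One can always find a new column that misses only about $x/2$ of the current rows. Adding such columns one at a time would use up the surplus after $O(\log t)$ steps. However, there are so many such columns that $\Omega(\log(t/x))$ of them must miss almost the same rows. We add these together, and the whole batch costs only a constant fraction of the surplus. The surplus lasts for $\Theta(\log t)$ batches, which supply the missing columns.

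In Section \ref{sec:setup} we fix the parameters. In Section \ref{sec:nbhd} we bound common neighborhoods from above and below, and deduce that useful columns are plentiful. In Section \ref{sec:add} we find the batches and finish the proof.

Three of the ingredients are standard. Lemma \ref{lem:upper} is the averaging behind \cite{KST}. Lemma \ref{lem:drc} is dependent random choice, for which see Fox and Sudakov \cite{FS}. Lemma \ref{lem:kernel} combines the usual counting bound for Tur\'an systems \cite{KNS} with the averaging used in Johnson's bound for constant weight codes \cite{Joh}. We prove all three, and we use nothing from \cite{Mub,Per}.

\subsection{The setup}\label{sec:setup}

Fix $c'$ with $c<c'<c_p$. For $0<\eps<1/2$ put
\[
\beta=\frac{(1-\eps)p}{2},\qquad \kappa=\frac{(1-\eps)p}{2H(p)} .
\]
We fix $\eps$ so small that
\begin{equation}\label{eq:eps}
\frac{\kappa(1-2\eps)^2}{2\log(1/\beta)}>c' .
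\end{equation}
This is possible because the left side tends to $c_p$ as $\eps\to0$. Next let
\[
J=\lceil c'\log^2t\rceil,\qquad k=\lceil\log^3t\rceil,\qquad \rho=p-\frac3t,\qquad
\gamma=\left(\frac{\rho^{2J+k}}{t}\right)^{1/k}.
\]
Asymptotic notation refers to $t\to\infty$, and implied constants depend only on $p,c,c',\eps$. We assume throughout that $t$ is large. Since $J=o(k)$ and $\log t=o(k)$, we have
\begin{equation}\label{eq:gamma}
\gamma=p-o(1).
\end{equation}
The hypothesis on $n$ gives $\log n=\Omega(t)$, and in particular $n\ge t^3$.

Suppose for a contradiction that $G\subseteq K_{n,n}$ is $K_{t,t}$-free and has at least $(p-1/t)n^2$ edges. Delete every column of degree less than $(p-2/t)n$. At least $n^2/t$ edges remain. Write $X$ for the set of rows and $Y$ for the set of remaining columns, and from now on work in the graph between $X$ and $Y$. Then
\begin{equation}\label{eq:clean}
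|X|=n,\qquad m:=|Y|\ge \frac nt,\qquad \deg(y)\ge\Big(p-\frac2t\Big)n\quad\text{for all }y\in Y.
\end{equation}
For a set $S$ of vertices on one side, $N(S)$ denotes its \emph{common} neighborhood.

\subsection{Common neighborhoods}\label{sec:nbhd}

The absence of $K_{t,t}$ bounds the common neighborhood of every small set of rows.

\begin{lemma}\label{lem:upper}
If $B\subseteq X$ and $|B|\le t$, then $|N(B)|<t\rho^{|B|-t}$.
\end{lemma}

\begin{proof}
Suppose $|B|<t$. By \eqref{eq:clean}, each column has at least $(p-2/t)n-t\ge\rho n$ neighbors outside $B$. Hence some row outside $B$ is adjacent to at least $\rho|N(B)|$ columns of $N(B)$. Add this row to $B$ and repeat. We arrive at a set of $t$ rows with at least $\rho^{t-|B|}|N(B)|$ common neighbors, and this number must be less than $t$.
\end{proof}

Next we choose the starting configuration, in which a lower bound holds as well.

\begin{lemma}\label{lem:drc}
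There are sets $A_0\subseteq Y$ and $R\subseteq N(A_0)$ with $|A_0|=t-J$ and $|R|=2t$ such that every set of $t-2J$ rows of $R$ has at least $3t$ common neighbors.
\end{lemma}

\begin{proof}
Let $a=t-J$, and let $A$ be a uniformly random $a$-element subset of $Y$. A row of degree $d$ belongs to $N(A)$ with probability
\[
\binom da\Big/\binom ma\ge\left(\frac{\max\{d-t,0\}}{m}\right)^a .
\]
The right side is a convex increasing function of $d$. By \eqref{eq:clean}, the average degree of a row is at least $(p-2/t)m\ge\rho m+t$. Jensen's inequality and the estimate $\rho^a=\Omega(p^a)$ now give
\[
\E|N(A)|\ge n\rho^a=\Omega\big(p^{\,c\log^2t-J}\big)=e^{\Omega(\log^2t)}\ge 2t+1 .
\]

Call a set $B$ of $t-2J$ rows \emph{bad} if $|N(B)|<3t$. We have $B\subseteq N(A)$ exactly when $A\subseteq N(B)$. For a bad set this has probability at most $(3t/m)^a\le(3t^2/n)^a$. So the expected number of bad subsets of $N(A)$ is at most
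\[
n^{t-2J}\left(\frac{3t^2}{n}\right)^{a}=(3t^2)^a\,n^{-J}\le1,
\]
because $a\log(3t^2)=O(t\log t)$ and $J\log n=\Omega(t\log^2t)$.

Thus for some choice $A_0$ of $A$, the size of $N(A_0)$ exceeds the number of its bad subsets by at least $2t$. Delete one row from each bad subset, and let $R$ consist of $2t$ of the rows that are left.
\end{proof}

We fix $A_0$ and $R$ for the rest of the proof. Together, the two bounds give a column with prescribed neighbors and many further ones.

\begin{lemma}\label{lem:column}
Let $F\subseteq Y$ with $|F|\le2t$. Let $B$ and $U$ be disjoint subsets of $R$ with $|B|=t-2J-k$ and $|U|\ge k$. Then some column in $N(B)\setminus F$ has at least $\gamma|U|$ neighbors in $U$.
\end{lemma}

\begin{proof}
Let $K$ be a $k$-element subset of $U$. By Lemma \ref{lem:drc}, the set $B\cup K$ has at least $3t$ common neighbors. So $K$ lies in the neighborhood of some column of $N(B)\setminus F$. By Lemma \ref{lem:upper},
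\[
|N(B)|<t\rho^{-2J-k}=\gamma^{-k}.
\]
Hence the neighborhood of a single column $y\in N(B)\setminus F$ contains at least $\gamma^k\binom{|U|}k$ of the sets $K$. If $y$ has $z$ neighbors in $U$, then
\[
\gamma^k\binom{|U|}k\le\binom zk\le\left(\frac z{|U|}\right)^k\binom{|U|}k ,
\]
and so $z\ge\gamma|U|$.
\end{proof}

\subsection{Adding columns}\label{sec:add}

\subsubsection{Many sets with a large intersection}

We will apply the next lemma to the sets of rows missed by the available columns.

\begin{lemma}\label{lem:kernel}
Let $W$ be a set of size $w$, let $u\le w$, and let $\M$ be a family of subsets of $W$. Suppose that every $u$-element subset of $W$ contains a member of $\M$. Then there is an $r\le u$, which is the size of a member of $\M$, with the following property. For each $0\le\ell\le r$, some set of size $r-\ell$ is contained in at least
\[
\frac{\binom{w-r+\ell}{\ell}}{(u+1)\binom ur}
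\]
members of $\M$ of size $r$.
\end{lemma}

\begin{proof}
Let $\delta_r$ be the proportion of the $r$-element subsets of $W$ that belong to $\M$. A uniformly random $u$-element subset of $W$ contains on average $\delta_r\binom ur$ members of size $r$, and it always contains some member. So $\sum_{r=0}^u\delta_r\binom ur\ge1$, and we can fix $r\le u$ with
\[
\delta_r\ge\frac1{(u+1)\binom ur}.
\]
Choose a set $Z\subseteq W$ of size $r-\ell$ uniformly at random, and then choose uniformly one of its $\binom{w-r+\ell}{\ell}$ supersets of size $r$. The result is a uniformly random $r$-element set. Therefore, for some $Z$, the proportion of these supersets that lie in $\M$ is at least $\delta_r$.
\end{proof}

\subsubsection{One batch of columns}

The following lemma is the main step.

\begin{lemma}\label{lem:batch}
Let $A\subseteq Y$ with $|A|\le t$. Let $W\subseteq R$ with $|W|=t+x$, where $\log^4t\le x\le t^{1-\eps}$, and put
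\[
j=\lfloor\kappa\log(t/x)\rfloor .
\]
Then there are $j$ columns outside $A$ that have at least $t+\beta x$ common neighbors in $W$.
\end{lemma}

\begin{proof}
All estimates below are uniform in $x$. Note that $j=\Theta(\log t)$. Set $w=t+x$ and
\[
u=x+2J+k=(1+o(1))x,\qquad\text{so that}\qquad w-u=t-2J-k .
\]
For a column $y$, let $M(y)$ be the set of rows of $W$ that are not adjacent to $y$. Call $y$ \emph{heavy} if $|M(y)|\le u/(2j)$. If there are $j$ heavy columns outside $A$, then their common neighborhood in $W$ has size at least
\[
t+x-\frac u2=t+\Big(\frac12-o(1)\Big)x\ge t+\beta x ,
\]
and we are done. So we may assume that the set $F$, consisting of $A$ and all heavy columns, has size at most $t+j\le2t$.

Define
\[
\M=\{M(y):\ y\in Y\setminus F,\ |M(y)|\le(1-\gamma)u\}.
\]
Let $U$ be any $u$-element subset of $W$, and apply Lemma \ref{lem:column} with $B=W\setminus U$. We obtain a column $y\notin F$ with $M(y)\subseteq U$ and $|M(y)|\le(1-\gamma)u$. Thus $\M$ satisfies the hypothesis of Lemma \ref{lem:kernel}. Let $r$ be given by that lemma. Since $r$ is the size of a member of $\M$,
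\[
\frac u{2j}<r\le(1-\gamma)u .
\]
Put
\[
s=u-r\ge\gamma u,\qquad \ell=\left\lfloor\frac s{2j}\right\rfloor .
\]
Then $\ell\le u/(2j)$, so $\ell<r$ and $\ell\le x/2$. Also $s=\Omega(\log^4t)$, so $\ell=(1-o(1))s/(2j)$.

We now compare the two binomial coefficients in Lemma \ref{lem:kernel}. As $w-r\ge w-u\ge t/2$, we have
\[
\binom{w-r+\ell}{\ell}\ge\left(\frac{w-r}{\ell}\right)^\ell\ge\left(\frac tx\right)^\ell .
\]
Since $\log(t/x)\ge j/\kappa$, it follows that
\begin{equation}\label{eq:top}
\log\binom{w-r+\ell}{\ell}\ge(1-o(1))\frac{s}{2\kappa}=\frac{1-o(1)}{1-\eps}\cdot\frac{H(p)}p\,s .
\end{equation}
The function $H$ is concave and vanishes at $0$, so $H(z)/z$ is decreasing. Using the entropy bound for binomial coefficients, the inequality $s/u\ge\gamma$ and \eqref{eq:gamma}, we get
\begin{equation}\label{eq:bottom}
\log\binom ur=\log\binom us\le uH(s/u)\le\frac{H(\gamma)}{\gamma}\,s=(1+o(1))\frac{H(p)}p\,s .
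\end{equation}
By Lemma \ref{lem:kernel}, \eqref{eq:top} and \eqref{eq:bottom}, some set $Z$ of size $r-\ell$ is contained in at least
\[
\frac{e^{\Omega(s)}}{u+1}=e^{\Omega(u)}\ge j
\]
members of $\M$ of size $r$.

Take $j$ distinct such members $M(y_1),\dots,M(y_j)$ with $y_1,\dots,y_j\notin F$. The columns $y_1,\dots,y_j$ are then distinct and lie outside $A$. Each $M(y_i)$ has exactly $\ell$ elements outside $Z$, so
\[
|M(y_1)\cup\dots\cup M(y_j)|\le r+j\ell\le u-\frac s2\le\Big(1-\frac\gamma2\Big)u .
\]
Hence the common neighborhood of $y_1,\dots,y_j$ in $W$ has size at least
\[
t+x-\Big(1-\frac\gamma2\Big)u=t+\Big(\frac p2-o(1)\Big)x\ge t+\beta x . \qedhere
\]
\end{proof}

\subsubsection{Final count of the columns}

Let
\[
I=\left\lfloor\frac{(1-2\eps)\log t}{\log(1/\beta)}\right\rfloor,\qquad
x_i=\lfloor\beta^it^{1-\eps}\rfloor,\qquad j_i=\lfloor\kappa\log(t/x_i)\rfloor\qquad(0\le i\le I).
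\]
Then $\log^4t\le\lfloor t^\eps\rfloor\le x_i\le t^{1-\eps}$ for all these $i$. Moreover $x_{i+1}$ is an integer smaller than $\beta x_i+1$, so $x_{i+1}\le\lceil\beta x_i\rceil$.

We construct sets of columns $A_0\subseteq A_1\subseteq\dots\subseteq A_I$ and sets of rows $R\supseteq W_0\supseteq\dots\supseteq W_I$ such that
\[
W_i\subseteq N(A_i),\qquad |W_i|=t+x_i,\qquad |A_i|=t-J+j_0+\dots+j_{i-1}.
\]
The set $A_0$ comes from Lemma \ref{lem:drc}, and $W_0$ is any subset of $R$ of size $t+x_0$. Suppose that $A_i$ and $W_i$ have been constructed and $i<I$. Since $G$ is $K_{t,t}$-free, $|A_i|<t$. So Lemma \ref{lem:batch} gives $j_i$ columns outside $A_i$ with at least $t+\lceil\beta x_i\rceil\ge t+x_{i+1}$ common neighbors in $W_i$. Add these columns to $A_i$ to form $A_{i+1}$, and let $W_{i+1}$ consist of $t+x_{i+1}$ of those common neighbors.

We have $j_i\ge\kappa i\log(1/\beta)-1$. Hence, by \eqref{eq:eps},
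\[
\sum_{i=0}^{I-1}j_i\ge\kappa\log(1/\beta)\binom I2-I
=\left(\frac{\kappa(1-2\eps)^2}{2\log(1/\beta)}-o(1)\right)\log^2t\ge J .
\]
So $|A_I|\ge t$, while $|W_I|\ge t$ and $W_I\subseteq N(A_I)$. This gives a $K_{t,t}$ in $G$, a contradiction. Theorem \ref{thm:density} is proved. \qed

\subsection{The Ramsey bounds}

\begin{proof}[Proof of Corollary \ref{cor:ramsey} and Theorem \ref{thm:main}]
In a $q$-coloring of $K_{n,n}$, some color has at least $n^2/q$ edges, and Theorem \ref{thm:density} applies with $p=1/q$. In a $q$-coloring of $K_n$, let $\Gamma$ be the graph of a most frequent color. Take two copies of its vertex set, and join $v$ in the first copy to $v'$ in the second whenever $vv'$ is an edge of $\Gamma$. This bipartite graph has at least $n(n-1)/q\ge(1/q-1/t)n^2$ edges, so it contains a $K_{t,t}$. Since $\Gamma$ has no loops, the two sides of this $K_{t,t}$ correspond to disjoint sets of vertices, and so $\Gamma$ contains $K_{t,t}$. This proves (i). Theorem \ref{thm:main} follows from the case $q=2$, because $c_{1/2}\log^2t=(\log_2t)^2/16$.

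For (ii), let $t=\lceil Cs\rceil$, so that $(1-p)^{-t}=O(p^{-s})$. In a blue-red coloring of $K_{n,n}$, either blue has density at least $p$ or red has density at least $1-p$. Apply Theorem \ref{thm:density} with parameters $(p,s)$ in the first case and $(1-p,t)$ in the second. In both cases it suffices that $n\ge p^{-s}e^{-c''\log^2s}$, for a small enough constant $c''=c''(C)>0$.
\end{proof}

\section{Conclusion}

Theorem \ref{thm:main} shows that $b(t,t)/2^t$ tends to zero faster than any power of $1/t$. It does not narrow the exponential gap, and the main open question is whether $b(t,t)\le(2-\delta)^t$ for some $\delta>0$. We have not tried to optimize the constant $1/16$. Going beyond the order $\log^2t$ in the exponent seems to need another idea, since our argument has only $O(\log t)$ batches of $O(\log t)$ columns each. A natural intermediate goal is a bound of the form $2^{t-t^{\delta}}$. Finally, the gain here comes from having many rows to choose from when deciding which ones to give up. It therefore says nothing about $b(s,t)$ for fixed $s$, and in particular nothing about the question, highlighted in \cite{BB}, of whether $b(2,t)=o(t^{2-\delta})$ for some $\delta>0$.

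\end{document}
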